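# On the Multiplicity One Theorem for mean curvature flows of surfaces: a proof by the maximum principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bamler and Kleiner showed that every blow-up limit of a bounded almost regular mean curvature flow in $\mathbb R^3$ is again almost regular, and hence has multiplicity one. We give a short proof of this theorem in its full generality. We introduce a two-point function, defined by touching ellipsoids, whose evolution inequality has the reaction term $|A|^3$, and we compare it with a heat potential of $|A|^2$. No structure theory of shrinkers or minimal surfaces is needed.

## 1. Introduction

### 1.1. Background and overview

A family of embedded surfaces $\mathcal M_t\subset\mathbb R^3$ is a mean curvature flow if its normal velocity equals its mean curvature vector $\mathbf H$. Compact flows become singular in finite time, and their singularities are studied by rescaling. By Huisken's monotonicity formula [Hu2], the rescalings about a fixed point subconverge to a self-similar weak solution, called a tangent flow. Ilmanen [I2] proved that its support is smooth. His argument allows several sheets, perhaps joined by small necks, to converge to the same limit. He conjectured that this does not occur.

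**Multiplicity One Conjecture.** *Tangent flows of compact embedded mean curvature flows in $\mathbb R^3$ have multiplicity one.*

White [W1] settled the mean convex case, for which Andrews [A] later found a maximum principle proof. Li and Wang [LW] treated flows with type I mean curvature. Bamler and Kleiner [BK] proved the conjecture in a much stronger form, which covers flows through singularities and blow-ups with moving centers. Their proof decomposes spacetime into sheets, necks modeled on minimal surfaces, and a remainder. It then estimates the effect of each part on an integral of the logarithm of the sheet separation.

Two other arguments have appeared recently, both for tangent flows.

- Sun, Wang and Xue [SWX] treat the first singular time, using a monotonicity formula for the energy of harmonic extensions. They rely on Ilmanen's smoothness theorem and on the compactness and connectedness of shrinkers.
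- Han [Ha] adapts the method of Li and Wang to flows of spheres, relying on the classification of genus zero shrinkers. He also reports a proof by H. Li, which we have not seen.

In this paper we prove the full theorem of Bamler and Kleiner by applying the maximum principle to a single function. We do not decompose the flow, and we use none of these results on shrinkers. Beyond the basic theory of Brakke flows, the only geometric input is Ilmanen's local Gauss–Bonnet inequality.

### 1.2. Statement of the main results

Almost regular flows are recalled in Definition 2.6. They include all compact, smooth, embedded flows.

**Theorem 1.1** (Bamler–Kleiner [BK, Theorem 1.2])**.** *Let $\mathcal M\subset\mathbb R^3\times I$ be a bounded almost regular mean curvature flow. Let $\lambda_i\to\infty$ and let $(x_i,t_i)$ be a bounded sequence. Then every weak limit of the Brakke flows of $\lambda_i(\mathcal M-(x_i,t_i))$ is the Brakke flow of an almost regular flow. In particular, at almost every time it is a smooth embedded surface of multiplicity one.*

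As in [BK], the limit is taken over the open limiting time-interval. If $\inf I\notin I$, it is understood that $\liminf t_i>\inf I$. This is implicit in [BK], and it is necessary, as one sees from two round spheres that touch at time $\inf I$.

To state the key estimate, let $(x,t)$ be a regular point of $\mathcal M$ with unit normal $\mathbf N$. For $y\ne x$ write $z=y-x$ and $h=\langle z,\mathbf N\rangle$, and set

$$Z(x,y)=\frac{2h}{|z|^2+h^2},\qquad k_\pm(x,t)=\max\Big\{0,\sup_{y\in\mathcal M_t\setminus\{x\}}\pm Z(x,y)\Big\},\qquad k=k_++k_-.\tag{1.2}$$

We call $k$ the **contact curvature**. It does not depend on the choice of $\mathbf N$. At singular points we set $k=\infty$. The set $\{Z(x,\cdot)>c\}$ is an ellipsoid of height $1/c$, tangent to $\mathcal M_t$ at $x$. So $k$ is large where the surface is strongly curved or close to another sheet.

Let $\rho_{X_0}$ be the Gaussian weight centered at $X_0=(x_0,t_0)$. We say that $\mathcal M$ is **$a$-separated at $(X_0,\tau)$** if $t_0-\tau$ is a regular time and

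$$\int_{\mathcal M_{t_0-\tau}\cap\{k>1/(a\sqrt\tau)\}}\rho_{X_0}\,d\mathcal H^2\le\frac1{10}.$$

This property persists when $a$ is decreased.

**Theorem 1.3.** *Let $\mathcal M$ be a bounded almost regular flow over $[0,T)$, $T<\infty$. There are $a,q>0$, depending only on $\mathcal M_0$, $T$ and the genus of $\mathcal M$, with the following property. If $X_0=(x_0,t_0)\in\mathbb R^3\times(0,T]$, $0<\tau<qt_0$ and $t_0-\tau$ is a regular time, then $\mathcal M$ is $a$-separated at $(X_0,\tau)$.*

### 1.3. Outline of the proof

The central computation is the inequality

$$\square k+\frac43\frac{|\nabla k|^2}{k}\le C_0|A|^3,\qquad \square=\partial_t-\Delta,\tag{1.4}$$

which holds on sheets and necks alike. It rests on two features of (1.2). Using ellipsoids instead of balls improves the familiar reaction term $|A|^2k$ to $|A|^3$. Adding the two sides, instead of taking their maximum, produces a gradient term with coefficient larger than $1$. As a result, $k^{-\gamma}$ is a supersolution of $\square+\gamma C_0|A|^3/k$ for $0<\gamma\le\frac13$.

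Now pass from scale $1$ to a fixed smaller scale, and let $U$ be the heat potential of $|A|^2$. By the Gauss–Bonnet inequality, $U$ is bounded on average. So for large $L$ the barrier $U/L$ is small on most of the surface. It absorbs the error term in two situations.

- If $\gamma\ll 1/L$, it always does. So the separation deteriorates by at most a fixed factor.
- If the Gaussian area is almost constant, it does so even for $\gamma=\frac13$, apart from a small set of times. Necks are then almost static, and the potential of a static neck diverges like $\int dt/t$. So on $\{U<L\}$ there are no necks, and $|A|\ll k$ wherever $k$ is large. In this case the separation does not deteriorate at all.

By monotonicity, the second situation occurs at all but boundedly many scales. This gives Theorem 1.3, which rules out multiple planes as blow-up limits. We then bound the reciprocal of the regularity scale by the maximal function of $|A|$, and Theorem 1.1 follows from the Hardy–Littlewood inequality.

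Several ideas come from earlier work. The two-point method is due to Huisken [Hu3] and Andrews [A]; see [ALM] for its viscosity form and [N] for a probabilistic counterpart on minimal surfaces. The gradient term in Lemma 3.4 is modeled on Brendle's inequality for touching balls [Bre]. From [BK] we take the strategy of treating a separation as a supersolution, showing that necks are negligible, and charging the errors to the Gaussian area. The arguments for Lemma 2.10(a) and for passing the final integral bound to the limit also follow [BK], but we quote no result from that paper. An iteration over long steps with a small exceptional set also appears in [SWX], and [Ha] tracks a median of the separation. The selection of a scale in Lemma 6.2 is as in [CHN]. To our knowledge, inequality (1.4) and the use of $U$ as a barrier in this problem are new.

### 1.4. Structure of the paper

Section 2 collects definitions and standard facts. In Section 3 we prove (1.4), and in Section 4 we derive the comparison with heat potentials. Section 5 contains the proof of Theorem 1.3, and Section 6 the proof of Theorem 1.1.

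## 2. Preliminaries

### 2.1. Terminology and basic definitions

We write $X=(x,t)$ for points of spacetime and $O=(0,0)$ for its origin. We set $P(X,r)=B(x,r)\times[t-r^2,t+r^2]$ and use the parabolic distance $\max\{|x-x'|,|t-t'|^{1/2}\}$. For $\mathcal M\subset\mathbb R^3\times I$ we denote time-slices by $\mathcal M_t$, time-slabs by $\mathcal M_J$, and parabolic rescalings by $\lambda(\mathcal M-X)$.

A closed subset $\mathcal M\subset\mathbb R^3\times I$ is a **weak set flow** if every compact smooth flow that is disjoint from it at one time remains so afterwards. Comparison with spheres gives

$$\operatorname{dist}^2(y,\mathcal M_{t-\sigma})\le\operatorname{dist}^2(y,\mathcal M_t)+4\sigma.\tag{2.1}$$

A point of $\mathcal M$ is **regular** if near it $\mathcal M$ is a smooth family of embedded surfaces. A time $t$ is regular if all points of $\mathcal M_t$ are. On the regular part $\mathcal M_{\rm reg}$ we let $\partial_t$ be the derivative along normal trajectories. We set $A=-\nabla\mathbf N$, so that $\mathbf H=(\operatorname{tr}A)\mathbf N$. Viewing $A$ as an endomorphism, we have [Hu1]

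$$\square x=0,\qquad\square\mathbf N=|A|^2\mathbf N,\qquad\square A=|A|^2A.\tag{2.2}$$

The Gaussian weight is $\rho_{(x,t)}(y,t')=\frac1{4\pi(t-t')}e^{-|x-y|^2/4(t-t')}$ for $t'<t$, and $0$ otherwise. For a function $F$ on spacetime, $\square F=\frac{\partial F}{\partial t}-\operatorname{tr}_{T\mathcal M_t}D^2F$. So, as a function of its *center* $X=(x,t)\in\mathcal M_{\rm reg}$ with $t>t'$,

$$\square_X\,\rho_X(y,t')=\frac{|(x-y)^\perp|^2}{4(t-t')^2}\,\rho_X(y,t')\ge0.\tag{2.3}$$

All Brakke flows $(\mu_t)$ are two-dimensional and integral. The Gaussian area is $\Theta_X(\tau)=\int\rho_X\,d\mu_{t-\tau}$, and its limit as $\tau\to0$ is the Gaussian density. A Brakke flow is regular at a point if near this point it is a smooth flow of multiplicity one. It is **unit-regular** if it is regular at all points of density one.

### 2.2. Local scale and almost regular flows

The two definitions in this subsection are those of [BK].

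**Definition 2.4.** Let $\mathcal M$ be a weak set flow and $X=(x,t)\in\mathbb R^3\times I$. Call $r>0$ *admissible* for $X$ if:

1. $[t-r^2,t+r^2]\cap I$ is compact.
2. All points of $\mathcal M\cap P(X,r)$ are regular and satisfy $|A|\le10^{-2}r^{-1}$.
3. All time-slices of $\mathcal M\cap P(X,r)$ are connected or empty.

The **local scale** $r_{\rm loc}(X)$ is the supremum of the admissible radii. It is $0$ at singular points.

**Lemma 2.5.**

(a) *$r_{\rm loc}$ is $1$-Lipschitz for the parabolic distance, and $r_{\rm loc}^2(x,\cdot)$ is $1$-Lipschitz.*

(b) *Suppose that $\mathcal M^i\to\mathcal M^\infty$ in the local Hausdorff sense and that $r^{\mathcal M^i}_{\rm loc}(X)\ge r>0$. Then the convergence is smooth and single-sheeted in the interior of $P(X,r)$, and $r_{\rm loc}^{\mathcal M^\infty}(X)\ge r$.*

*Proof.* Let $r$ be admissible for $X$ and let $D$ be a time-slice of $\mathcal M\cap P(X,r)$. For $x'\in B(x,r)$ the function $|\cdot-x'|^2$ is strictly convex on $D$, by the curvature bound. Take $x'=x$ and minimize length within a sublevel set. This shows that any two points of $D$ are joined by a geodesic in $D$. By convexity, this geodesic stays in every ball $B(x',r')\subset B(x,r)$ containing its endpoints. Hence $r'$ is admissible for $X'$ whenever $P(X',r')\subset P(X,r)$, which gives (a).

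These geodesics have curvature at most $10^{-2}r^{-1}$ in $\mathbb R^3$, so $D$ is a single graph of small slope. Assertion (b) follows from interior derivative estimates. The limiting slices are connected because the geodesics subconverge. ∎

**Definition 2.6.** A weak set flow $\mathcal M\subset\mathbb R^3\times I$ is **almost regular** if:

1. Almost all times, and all times in $I\cap\partial I$, are regular.
2. The integral $\iint r_{\rm loc}^{-2}\,d\mathcal H^2dt$ over $\mathcal M_{\rm reg}\cap K$ is finite for every compact $K\subset\mathbb R^3\times I$.
3. The genus of $\mathcal M_t$ is bounded uniformly over almost all $t$.
4. There is a unit-regular Brakke flow with $\mu_t=\mathcal H^2\llcorner\mathcal M_t$ for almost all $t$ and for $t\in I\cap\partial I$.

It is **bounded** if its time-slices, and hence its slabs over compact intervals, are compact.

### 2.3. Further properties of mean curvature flows

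We use the following results.

**(F1) Monotonicity** ([Hu2], [I2, Lemma 7]). A Brakke flow with bounded area ratios satisfies
$$\int_{t_0-\tau_2}^{t_0-\tau_1}\!\!\int\Big|\mathbf H+\frac{(x-x_0)^\perp}{2(t_0-t)}\Big|^2\rho_{X_0}\,d\mu_t\,dt\le\Theta_{X_0}(\tau_2)-\Theta_{X_0}(\tau_1).$$
Moreover, $\Theta_{X_0}(\tau)\ge1$ if $X_0$ lies in its spacetime support.

**(F2) Compactness** ([I1, §§7, 10]). A sequence of Brakke flows with uniform local mass bounds subconverges to a Brakke flow, in the sense that $\mu^i_t\to\mu_t^\infty$ for all $t$. For almost every $t$, a further subsequence converges as varifolds. The support of a Brakke flow is a weak set flow. For $0\le\varphi\in C_c^2(\mathbb R^3)$, the function $t\mapsto\int\varphi\,d\mu_t$ is locally the sum of a non-increasing and a linear function.

**(F3) Local regularity** ([Bra], [W2], [SW, §4]). A limit of unit-regular flows is unit-regular, and the convergence is smooth near each of its regular points.

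**(F4) Local Gauss–Bonnet inequality** ([I2, Theorem 3]). If a closed surface $\Sigma\subset\mathbb R^3$ has total genus and area ratios at most $D$, then
$$\int_{\Sigma\cap B(x,r)}|A|^2\le2\int_{\Sigma\cap B(x,2r)}|\mathbf H|^2+C(D).$$

We also use the constancy theorem [S, §41]: a stationary $2$-varifold supported in a plane is a constant multiple of that plane.

A **$\Lambda$-flow** is a bounded almost regular flow over an interval $[t_-,t_+)$ that has genus at most $\Lambda$ and satisfies

$$\int\frac1{4\pi\tau}e^{-|y-x|^2/4\tau}\,d\mu_t(y)\le\Lambda\qquad\text{for all }x,\ t\text{ and }\tau>0.\tag{2.7}$$

This notion is invariant under rescaling. By (F1), every bounded almost regular flow over $[0,T)$ is a $\Lambda$-flow, with $\Lambda$ depending only on $\mathcal M_0$ and the genus. Applying (2.7) with $2\tau$ gives

$$\int_{\mathbb R^3\setminus B(x,R\sqrt\tau)}\rho_{(x,t)}\,d\mu_{t-\tau}\le2\Lambda e^{-R^2/8}.\tag{2.8}$$

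So there are constants $C$ and $R_0\ge1$, depending only on $\Lambda$, such that

$$\mu_t(B(x,r))\le Cr^2,\qquad\text{and}\qquad\mu_{t-\tau}\big(B(x,R_0\sqrt\tau)\big)\ge\tau\quad\text{if }(x,t)\text{ is in the support}.\tag{2.9}$$

These bounds also hold for limits of $\Lambda$-flows. They imply that supports converge in the local Hausdorff sense. By (2.1) and (2.9), a $\Lambda$-flow is the support of its Brakke flow. By unit-regularity, $\mu_t=\mathcal H^2\llcorner\mathcal M_t$ at every regular time.

**Lemma 2.10.** *Let $\mathcal M^i$ be $\Lambda$-flows whose time-intervals exhaust $\mathbb R$ and which converge to $(\mu_t^\infty)$.*

(a) *Let $J=(-\infty,0)$, or let $J=(-\infty,0]$ and assume that $0$ is a regular time of each $\mathcal M^i$. Suppose that $\iint|\mathbf H|^2d\mu^i_tdt\to0$ on compact subsets of $\mathbb R^3\times J$. Then there is a stationary integral varifold $V$ with $\mu_t^\infty=V$ for all $t\in J$.*

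(b) *If $\mu_t^\infty=\mathcal H^2\llcorner\Pi$ for all $t<0$, where $\Pi$ is a plane through the origin, then $r_{\rm loc}^{\mathcal M^i}(O)\to\infty$.*

*Proof.* (a) For regular times $t_1<t_2$ and $\varphi\in C^1_c(\mathbb R^3)$ we have
$$\int\varphi\,d\mu^i_t\,\Big|_{t=t_1}^{t=t_2}=\int_{t_1}^{t_2}\!\!\int\big(D\varphi\cdot\mathbf H-\varphi|\mathbf H|^2\big)\,d\mu^i_t\,dt.$$
To see this, apply the formula for smooth flows to $\varphi\,\zeta(r_{\rm loc}/\varepsilon)$, where $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Lemma 2.5 gives $|\partial_tr_{\rm loc}|\le r_{\rm loc}^{-1}$. So the extra term is at most $C\iint_{\{r_{\rm loc}\le2\varepsilon\}}r_{\rm loc}^{-2}$, which tends to $0$ with $\varepsilon$ by Definition 2.6.

Letting $i\to\infty$, we find that $\mu_t^\infty$ is the same measure $V$ for all $t\in J$ that are regular for every $\mathcal M^i$. By (F2) this extends to all $t\in J$, and $V$ is stationary.

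(b) For large $\tau$ the limit has $\Theta_X(\tau)=e^{-\operatorname{dist}^2(x,\Pi)/4\tau}$. By (F1) its support lies in $\Pi\times\mathbb R$ and consists of points of density one. By (F3) these points are regular. So the support is open and closed in $\Pi\times\mathbb R$, and $\mathcal M^i\to\Pi\times\mathbb R$ smoothly. ∎

## 3. Evolution of the contact curvature

Let $\mathcal M$ be a $\Lambda$-flow over $I$. If $y(\sigma)$ is the geodesic in $\mathcal M_t$ leaving a regular point $x$ in a unit direction $e$, then

$$Z(x,y(\sigma))=A(e,e)+\tfrac\sigma3\nabla A(e,e,e)+O(\sigma^2).\tag{3.1}$$

Thus $k$ is finite on $\mathcal M_{\rm reg}$, and the tensors $S_\pm=k_\pm\operatorname{id}\mp A$ are non-negative. Moreover,

$$S_++S_-=k\operatorname{id},\qquad|A|\le2k,\qquad|\langle y-x,\mathbf N\rangle|\le k\,|y-x|^2\quad\text{for }y\in\mathcal M_t.\tag{3.2}$$

By (3.1) and the closedness of $\mathcal M$, the function $k$ is upper semi-continuous on $\mathcal M$. On a regular time-slice it is also lower semi-continuous, since $k_\pm$ are suprema of continuous functions.

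**Proposition 3.3.** *There is a universal constant $C_0$ such that (1.4) holds in the viscosity sense at every $X=(x,t)\in\mathcal M_{\rm reg}$ with $t>\inf I$ and $k(X)>0$. That is, let $\phi$ be smooth near $X$, with $\phi(X)=k(X)$ and with $\phi\ge k$ at times $\le t$. Then $\square\phi+\frac43|\nabla\phi|^2/\phi\le C_0|A|^3$ at $X$.*

We first treat one side of the surface at a regular time.

**Lemma 3.4.** *Let $X=(x,t)\in\mathcal M$, where $t>\inf I$ is a regular time. Then there are a vector $\xi\in T_x\mathcal M_t$ and a smooth function $u\le k_+$ near $X$, with $u(X)=k_+(X)$, such that at $X$*

$$\square u\le-1.4\,Q+C|A|^3,\qquad|\nabla u-S_+\xi|^2\le k_+\big(10^{-4}Q+C|A|^3\big).\tag{3.5}$$

*Here $Q=\langle S_+\xi,\xi\rangle\ge0$ and $C$ is universal.*

*Proof.* If $k_+(X)=0$, take $u=0$ and $\xi=0$. Otherwise rescale so that $k_+(X)=1$.

*Case 1: $1$ is an eigenvalue of $A$ at $X$.* By (3.1) we have $\nabla A(e,e,e)=0$ for all $e\in\ker S_+$. Since $\nabla A$ is totally symmetric, its restriction to $\ker S_+$ vanishes. Choose an orthonormal basis $e_1,e_2$ with $e_1\in\ker S_+$. Then $\nabla A(e_1,e_1,\cdot)=S_+\xi$ for some $\xi\perp\ker S_+$.

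Extend $e_1$ to a unit tangent field $e$ near $X$ with $\nabla_1e=\xi$ and $\nabla_2e=0$ at $X$. Set $u=A(e,e)=1-\langle(\operatorname{id}-A)e,e\rangle$. Using $S_+e_1=0$ and (2.2), we obtain at $X$
$$\nabla u=S_+\xi,\qquad\square u=|A|^2-4\nabla A(e_1,e_1,\xi)+2Q=|A|^2-2Q.$$
As $|A|\ge1$, this gives (3.5).

*Case 2: $1$ is not an eigenvalue of $A$ at $X$.* Then $Z(x,y)=1$ for some $y\in\mathcal M_t\setminus\{x\}$. Choose an orthonormal basis $e_1,e_2$ of $T_x\mathcal M_t$ such that $z=h(\mathbf N+pe_1)$ with $p\ge0$. The equation $Z=1$ says that $h=2/(2+p^2)$. Set $b=1-h\in[0,1)$ and $\kappa=(1-2bh)^{-1/2}$. Since $2bh\le\frac12$, we have
$$hp^2=2b,\qquad|z|^2=h(1+b),\qquad0\le\kappa-1\le2bh.$$

Let $\Psi=2/Z=|z|^2/h+h$. The gradient of $\Psi(x,\cdot)$ at $y$ is $2pe_1+(2-p^2)\mathbf N$, and it is normal to $\mathcal M_t$ at $y$. Hence
$$e_1'=\kappa\big((1-2b)e_1-hp\,\mathbf N\big),\qquad e_2'=e_2$$
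is an orthonormal basis of $T_y\mathcal M_t$.

We now let the second point move with the first. At time $t$ we identify neighborhoods of $x$ and $y$ by the normal coordinates associated with $(e_i)$ and $(e_i')$. We extend this identification to nearby times along normal trajectories. Then $z$, $h$, $\Psi$ and $u:=2/\Psi$ become smooth functions near $X$, with $u\le k_+$ and $u(X)=1$.

At $X$ we have $\nabla_iz=e_i'-e_i$ and, by (2.2), $\square z=0$. Therefore
$$\nabla_ih=-hp\,(\kappa\delta_{1i}+A_{1i}),\qquad\square h=h|A|^2+2\big(\kappa(1-2b)-1\big)A_{11},$$
$$v_i:=\nabla_iz-\frac{\nabla_ih}h\,z=(\kappa-1)\delta_{1i}\,e_1+pA_{1i}\,z.$$
Regard $\Psi$ as a function of the independent variables $z$ and $h$. Its differential is $\frac2h\langle z,dz\rangle-p^2dh$, and its Hessian is $\frac2h\big|dz-\frac{dh}hz\big|^2$. The chain rule gives
$$\nabla u=-\tfrac12\nabla\Psi=p\,(e_1-bAe_1)$$
and
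$$\begin{aligned}\square u&=\frac{p^2}2\,\square h+\frac1h\sum_i|v_i|^2-2|\nabla u|^2\\&=-2p^2(1-A_{11})+\frac{(\kappa-1)^2}h+\big(p^2(\kappa-1)(3-2b)-4b\big)A_{11}+b|A|^2+2b(1+2b)|Ae_1|^2.\end{aligned}$$

Take $\xi=pe_1$, so that $Q=p^2(1-A_{11})\ge2b(1-A_{11})$. Note that $(\kappa-1)^2/h\le4b^2h\le b$ and $p^2(\kappa-1)\le4b$. Thus
$$\square u\le-2Q+b\,\big(1+8|A|+7|A|^2\big),\qquad|\nabla u-S_+\xi|^2=|hp\,Ae_1|^2\le2b|A|^2.$$
If $|A|\le\frac1{200}$, then $Q\ge1.99\,b$, and the two error terms are at most $0.6\,Q$ and $10^{-4}Q$, respectively. If $|A|\ge\frac1{200}$, then both are at most $C|A|^3$. This proves (3.5). ∎

The next lemma is needed only to pass through singular times.

**Lemma 3.6.** *Near any regular point after the initial time there is a constant $C$ such that $k(x_\sigma,t-\sigma)\ge k(x,t)-C\sigma$ for small $\sigma>0$. Here $(x_\sigma,t-\sigma)$ is the normal trajectory through $(x,t)$.*

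*Proof.* It suffices to treat $k_+$. Fix $r>0$ much smaller than the local scale at the given point, and let $y\in\mathcal M_t\setminus\{x\}$.

If $|y-x|\le r$, follow both points along their normal trajectories. By Taylor's theorem, $h$, $\partial_th$ and $\partial_t|z|^2$ are $O(|z|^2)$. So $|\partial_tZ|\le C$.

If $|y-x|\ge r$, let $F$ be the product of $Z(x,\cdot)$ with a fixed cutoff function of $|\cdot-x|/r$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. The Hessian of $F$ is bounded on $\mathbb R^3$. So $F\ge c-C|\cdot-y_0|^2$ for some $c$ and $y_0$, with equality at $y$. By (2.1) there is a point $y'\in\mathcal M_{t-\sigma}$ with $F(y')\ge Z(x,y)-4C\sigma$. Replacing $x$ and $\mathbf N$ by their values at time $t-\sigma$ changes $F$ by $O(\sigma)$, uniformly on $\mathbb R^3$.

In both cases $k_+(x_\sigma,t-\sigma)\ge Z(x,y)-C\sigma$, with $C$ independent of $y$. ∎

*Proof of Proposition 3.3.* Suppose first that $t$ is a regular time. Apply Lemma 3.4 with both choices of normal, and set $u=u_++u_-$ and $Q=Q_++Q_-$. Since $S_\pm\ge0$ and $S_++S_-=k\operatorname{id}$, the Cauchy–Schwarz inequality gives
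$$|S_+\xi_++S_-\xi_-|^2\le kQ.$$
So (3.5) implies $|\nabla u|\le1.02\sqrt{kQ}+C\sqrt{k|A|^3}$, and hence $|\nabla u|^2/k\le1.05\,Q+C|A|^3$. As $\frac43\cdot1.05=1.4$, we obtain
$$\square u+\tfrac43|\nabla u|^2/k\le C_0|A|^3.$$
The function $\phi$ touches $u$ from above at $X$. So $\nabla\phi=\nabla u$ and $\square\phi\le\square u$ there, and the assertion follows.

Now suppose that $t$ is a singular time. After adding $|x'-x|^4+(t'-t)^2$ to $\phi(x',t')$, we may assume that $X$ is the only zero of $\phi-k$ in a compact backward neighborhood $K\subset\mathcal M_{\rm reg}$ of $X$. The singular times form a closed null set. So there are smooth non-decreasing functions $\beta_j$ of time, with $0\le\beta_j\le1/j$ and with $\beta_j'\ge j$ at all singular times that occur in $K$.

Let $X_j$ minimize $\phi+\beta_j-k$ over $K$. Then $X_j\to X$ and $k(X_j)\to k(X)$. By Lemma 3.6 the values of $\beta_j'$ at $X_j$ are bounded. So for large $j$ the time of $X_j$ is regular. The first part of the proof now gives $\square\phi+\beta_j'+\frac43|\nabla\phi|^2/k\le C_0|A|^3$ at $X_j$. Drop the term $\beta_j'$ and let $j\to\infty$. ∎

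## 4. A comparison with heat potentials

Let $\mathcal M$ be a $\Lambda$-flow over $I\supset[-1,0)$ for which $-1$ is a regular time. Fix $t_1\in(-1,0)$ and set $J=I\cap[-2,t_1]$. For a lower semi-continuous function $f:\mathcal M_J\to[0,\infty]$ define
$$\|f\|=\int_J\int f\,d\mu_t\,dt,\qquad U_f(X)=\int_J\int f\rho_X\,d\mu_t\,dt.$$
Given $a>0$, we also set
$$E=\mathcal M_{-1}\cap B(0,10)\cap\{k>1/a\},\qquad G(X)=\frac{|x|^2+4(t+1)}{100}+\int_E\rho_X\,d\mu_{-1}.$$
For $t>-1$ the function $G$ is smooth, and $\square G\ge0$ by (2.3).

**Proposition 4.1.** *Let $0<\gamma\le\frac13$. Suppose that $\|f\|<\infty$ and that:*

(i) *$f\ge\omega\,r_{\rm loc}^{-2}$ for some $\omega>0$.*

(ii) *$f>\gamma C_0|A|^3/k$ at every regular point in $B(0,10)\times(-1,t_1]$ at which $k>1/a$ and $U_f<1$.*

*Then $(ak)^{-\gamma}+G+U_f\ge1$ on $\mathcal M_{(-1,t_1]}$.*

*Proof.* The function $w=(ak)^{-\gamma}$ is lower semi-continuous on $\mathcal M$. We will use twice the following consequence of (F1) and (2.8). For $X\in\mathcal M$, the measure $\rho_X\mu_{t-\tau}$ has mass at least $1-o(1)$ in any fixed ball about $x$, uniformly as $\tau\to0$.

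We first check that $\liminf(w+G)\ge1$ along any sequence in $\mathcal M_{(-1,t_1]}$ converging to a point $(x,-1)$. If $x\notin E$, then $|x|\ge10$ or $w(x,-1)\ge1$. If $x\in E$, then the integral in $G$ is at least $1-o(1)$, because $E$ is open in $\mathcal M_{-1}$.

Next we smooth the potential. Let $\zeta$ be smooth and non-decreasing, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. For $s>0$ set
$$U^s(x,t)=\int_J\zeta\Big(\frac{t-t'}s\Big)\int f\rho_{(x,t)}\,d\mu_{t'}\,dt'.$$
These functions are smooth on spacetime and increase to $U_f$ as $s\searrow0$. By (2.3),
$$\square U^s(x,t)\ge\int_J\frac1s\,\zeta'\Big(\frac{t-t'}s\Big)\int f\rho_{(x,t)}\,d\mu_{t'}\,dt'.\tag{4.2}$$

Suppose that $\Phi=w+G+U_f$ takes a value less than $1$. By the first step, $w+G+U^s$ attains its minimum $m_s$ over $\mathcal M_{(-1,t_1]}$ at a point $X_s$, and $X_s\to X\in\mathcal M_{(-1,t_1]}$ along a sequence $s\to0$. Monotonicity in $s$ gives $\liminf U^s(X_s)\ge U_f(X)$. Hence $\Phi(X)\le\liminf m_s<1$. On the other hand $m_s\le\Phi(X)$, so $w(X_s)\to w(X)$.

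The point $X=(x,t)$ is regular. Otherwise Lemma 2.5 would give $r_{\rm loc}\le R_0\sqrt\tau$ on $B(x,R_0\sqrt\tau)\times\{t-\tau\}$. Then (i) and (2.9) would imply $U_f(X)\ge c\int_0^{t+1}d\tau/\tau=\infty$. Since $\Phi(X)<1$, assumption (ii) therefore applies at $X$.

For small $s$ the point $X_s$ is regular, and $\phi=a^{-1}(m_s-G-U^s)^{-1/\gamma}$ touches $k$ from above there. Since $1+\gamma\le\frac43$ and $w(X_s)<1$, Proposition 3.3 gives, at $X_s$,
$$\square U^s\le-\square\big((a\phi)^{-\gamma}\big)=\frac{\gamma w}k\Big(\square\phi+(1+\gamma)\frac{|\nabla\phi|^2}\phi\Big)\le\gamma C_0\frac{|A|^3}k.$$
The right-hand side converges to its value at $X$. By (4.2) and the lower semi-continuity of $f$, the lower limit of the left-hand side is at least $f(X)$. This contradicts (ii). ∎

## 5. The main argument

Fix $\varrho\in(0,1)$ such that $\rho_X\le2\rho_O$ on $B(0,10)\times\{-1\}$ for all $X\in P(O,\varrho)$. Then fix $q=q(\Lambda)>0$ such that
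$$q\le\min\{\varrho^2,\tfrac1{64}\},\qquad2\Lambda e^{-\varrho^2/8q}\le\tfrac1{20}.$$
We write
$$D(t)=\int\Big|\mathbf H+\frac{x^\perp}{2|t|}\Big|^2\rho_O\,d\mu_t.$$

### 5.1. Necks have large potential

**Lemma 5.1.** *For all $L,\varepsilon>0$ there is a $\delta=\delta(L,\varepsilon,\Lambda)>0$ with the following property. Let $\mathcal M$ be a $\Lambda$-flow over $I\supset[-2,0)$. Let $X=(x,t)\in\mathcal M$, where $|x|\le10$ and $t\in[-1,-q^3]$ is a regular time. Suppose that*
$$k(X)\ge\frac1\delta,\qquad\int_{t-\sigma}^tD\le\delta\sigma\quad\text{for all }\sigma\in(0,1],\qquad\int_{-2}^t\int_{B(0,11)}|A|^2\rho_X\,d\mu_{t'}\,dt'\le L.$$
*Then $|A|(X)\le\varepsilon k(X)$.*

*Proof.* Consider counterexamples $\mathcal M^i$, $X_i$ with $\delta_i\to0$. Then $|A|(X_i)\to\infty$, so $r_i=r_{\rm loc}(X_i)\to0$. Replace $\mathcal M^i$ by $r_i^{-1}(\mathcal M^i-X_i)$ and pass to a limit $(\mu_t^\infty)_{t\in\mathbb R}$.

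Before rescaling, $\rho_O$ is bounded below and $|x|/|t|$ is bounded above on $B(0,11)\times[-2,-q^3]$. So for each $R$ and large $i$ the rescaled flows satisfy
$$\int_{-R}^0\int_{B(0,R)}|\mathbf H|^2\,d\mu^i_t\,dt\le C\big(\delta_iR+r_i^2R^3\big)\longrightarrow0.$$
By Lemma 2.10(a), $\mu_t^\infty=V$ for all $t\le0$, where $V$ is stationary. Since $r_{\rm loc}(O)=1$, Lemma 2.5(b) shows that in $B(0,1)$ the varifold $V$ is a smooth surface of multiplicity one through the origin. By that lemma and (F3), the convergence is smooth on $B(0,1)\times(-\infty,0]$.

The last hypothesis is scale invariant, so Fatou's lemma gives
$$\int_{B(0,1)}|A_V|^2(y)\Big(\int_{-\infty}^0\rho_O(y,t)\,dt\Big)\,dV(y)\le L.$$
The inner integral is infinite. So $V$ is flat in $B(0,1)$, and $|A|(O)\to0$ along the sequence. As $|A|(O)>\varepsilon k(O)$, we also have $k(O)\to0$. By (3.2), the varifold $V=\lim\mu_0^i$ is then supported in a plane. By the constancy theorem it is this plane with multiplicity one. Now Lemma 2.10(b) contradicts $r_{\rm loc}(O)=1$. ∎

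### 5.2. Passing from one scale to the next

**Proposition 5.2.** *There are $c,\delta\in(0,1]$, depending only on $\Lambda$, with the following property. Let $\mathcal M$ be a $\Lambda$-flow over $I\supset[-1,0)$ that is $a$-separated at $(O,1)$. Let $\tau\in[q^3,q]$ be such that $-\tau$ is a regular time. Then:*

(a) *$\mathcal M$ is $ca$-separated at $(O,\tau)$.*

(b) *If $-2\in I$, $a\le\delta$ and $\Theta_O(2)-\Theta_O(\tau)\le\delta^2$, then $\mathcal M$ is $a$-separated at $(O,\tau)$.*

*Proof.* We use the notation of Section 4 with $t_1=-\tau$, and we set $\eta=q^3/(10\Lambda)$.

**Claim 5.3.** *If Proposition 4.1 applies to $\gamma$ and $f$, and $\|f\|\le\eta$, then $\mathcal M$ is $2^{3-1/\gamma}a$-separated at $(O,\tau)$.*

*Proof.* By Fubini's theorem and (2.7), $\int U_f\,d\mu_{-\tau}\le\Lambda\eta$. Since $\rho_O\le1/(4\pi q^3)$ at time $-\tau$, the set $\mathcal M_{-\tau}\cap\{U_f>\frac14\}$ has Gaussian area at most $\frac1{20}$. By (2.8), so does $\mathcal M_{-\tau}\setminus B(0,\varrho)$. At all other points of $\mathcal M_{-\tau}$ we have $U_f\le\frac14$ and
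$$G\le\tfrac1{20}+2\int_E\rho_O\,d\mu_{-1}\le\tfrac14.$$
There Proposition 4.1 gives $(ak)^{-\gamma}\ge\frac12$. The claim follows because $\sqrt\tau\le\frac18$. ∎

Let $\chi$ be the indicator function of $B(0,11)$. By (F4) there is a constant $C_1=C_1(\Lambda)$ such that
$$\int\chi|A|^2\,d\mu_t\le C_1\big(1+D(t)\big)\qquad\text{for almost all }t\in J.\tag{5.4}$$
By (F1), $\int_JD\le\Lambda$. Set $L=3C_1(2+\Lambda)/\eta$ and
$$f_0=L^{-1}\chi|A|^2+\omega\,\big(1+r_{\rm loc}^{-2}\big),$$
with $f_0=\infty$ at singular points. By (5.4) and Definition 2.6, we can choose $\omega>0$ so small that $\|f_0\|\le\frac23\eta$. The number $\omega$ depends on the flow, but no other constant depends on $\omega$.

To prove (a), take $f=f_0$ and $\gamma=\min\{\frac13,\frac1{2C_0L}\}$. Assumption (ii) of Proposition 4.1 holds because $|A|\le2k$. So Claim 5.3 gives (a) with $c=2^{3-1/\gamma}$.

To prove (b), take $\gamma=\frac13$. Now $\int_JD\le\delta^2$. By the weak type inequality for the maximal function on $\mathbb R$, there is an open set $\mathcal T\subset\mathbb R$ of measure at most $10\delta$ such that every $t\in[-1,-\tau]\setminus\mathcal T$ is a regular time and satisfies
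$$\int_{t-\sigma}^tD\le\delta\sigma\qquad\text{for all }\sigma\in(0,1].$$
Set
$$f=f_0+C_0\,\mathbf 1_{\mathcal T}(t)\,\chi|A|^2.$$
By (5.4), the added term has norm at most $C_0C_1(10\delta+\delta^2)$. So $\|f\|\le\eta$ if $\delta$ is small.

It remains to check assumption (ii). At times in $\mathcal T$ it follows from $|A|\le2k$. At other times, a point of $B(0,10)$ with $k>1/a\ge1/\delta$ and $U_f<1$ satisfies the hypotheses of Lemma 5.1. Choose $\delta$ so small that this lemma applies with $\varepsilon=1/(C_0L)$. Then at such a point
$$\gamma C_0|A|^3/k\le L^{-1}|A|^2<f.$$
So Claim 5.3 gives (b). ∎

### 5.3. Proof of the key estimate

*Proof of Theorem 1.3.* Choose $\Lambda$ such that $\mathcal M$ is a $\Lambda$-flow, and let $q,c,\delta$ be as above. Since $\tau<qt_0$, there is a geometric sequence
$$t_0=\tau_0>\tau_1>\dots>\tau_n=\tau$$
with ratio in $[q^2,q)$. Perturb its intermediate terms so that all times $t_0-\tau_j$ are regular and $\tau_{j+1}/\tau_j\in[q^3,q]$.

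The flow is $a_0$-separated at $(X_0,\tau_0)$ for $a_0=\min\{\delta,(\sqrt T\max_{\mathcal M_0}k)^{-1}\}$. Apply Proposition 5.2 successively to the flows $\tau_j^{-1/2}(\mathcal M-X_0)$. For $j\ge1$ we have $2\tau_j\le\tau_{j-1}\le t_0$, so
$$\sum_{j=1}^{n-1}\big(\Theta_{X_0}(2\tau_j)-\Theta_{X_0}(\tau_{j+1})\big)\le2\Lambda.$$
Hence Assertion (b) applies at all but at most $N=1+2\Lambda\delta^{-2}$ steps. At the remaining steps we use Assertion (a). The theorem follows with $a=c^Na_0$. ∎

## 6. Proof of the main theorem

After restricting $\mathcal M$ and shifting time, we may assume that $I=[0,T)$ with $T<\infty$. The flow is smooth near time $0$. So if $\liminf t_i\le0$, the limit is a plane or empty, and there is nothing to prove. From now on, a **blow-up sequence** is a sequence $\mathcal M^i=\lambda_i(\mathcal M-(x_i,t_i))$ with $\lambda_i\to\infty$ and $\liminf t_i>0$. It consists of $\Lambda$-flows for a fixed $\Lambda$.

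**Lemma 6.1.** *Suppose that a blow-up sequence with $t_i\le T$ converges, for $t<0$, to a static plane $\Pi\ni0$ of multiplicity $m\ge1$. Then $m=1$.*

*Proof.* Fix a time $t<0$ that is regular for all $\mathcal M^i$, and fix $R>0$. Set $k_0=1/(a\sqrt{|t|})$, with $a$ from Theorem 1.3, and
$$\Sigma_i=\mathcal M^i_t\cap B(0,R)\cap\{k\le k_0\}.$$
By (3.2), $|\langle y-x,\mathbf N(x)\rangle|\le k_0|y-x|^2$ for all $x\in\Sigma_i$ and $y\in\mathcal M_t^i$. Since $\mathcal M^i_t\to\Pi$ in the local Hausdorff sense, the tangent planes along $\Sigma_i$ converge uniformly to $\Pi$. The same inequality then shows that, for large $i$, the orthogonal projection $\Sigma_i\to\Pi$ is injective. Its Jacobian tends to $1$, so $\limsup\int_{\Sigma_i}\rho_O\,d\mathcal H^2\le1$. Theorem 1.3 now gives
$$m\int_{\Pi\cap B(0,R)}\rho_O(\cdot,t)\,d\mathcal H^2\le1+\tfrac1{10}.$$
Let $R\to\infty$. ∎

Fix a blow-up sequence $\mathcal M^i$ with open limiting time-interval $I_\infty$. Let $K,K'\subset\mathbb R^3\times I_\infty$ be compact, with $K\subset\operatorname{Int}K'$. Consider the maximal functions
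$$A_i^*(X)=\sup_{r>0}\ r^{-4}\iint_{P(X,r)\cap K'}|A|\,d\mu^i_t\,dt.$$

**Lemma 6.2.** *There is a constant $C$ such that $r_{\rm loc}^{-1}\le C(1+A_i^*)$ on $\mathcal M^i_{\rm reg}\cap K$ for all large $i$.*

*Proof.* Otherwise, along a subsequence, there are points $X_i\in\mathcal M^i_{\rm reg}\cap K$ with $r_{\rm loc}(X_i)(1+A_i^*(X_i))\to0$. Since $\Theta_{X_i}$ is monotone and bounded, the pigeonhole principle gives scales $r_i$ such that
$$\frac{r_{\rm loc}(X_i)}{r_i}\to0,\qquad r_i\big(1+A_i^*(X_i)\big)\to0,\qquad\Theta_{X_i}(Rr_i^2)-\Theta_{X_i}(R^{-1}r_i^2)\to0\quad\text{for all }R>1.$$
The flows $\mathcal N^i=r_i^{-1}(\mathcal M^i-X_i)$ form a blow-up sequence whose time-intervals exhaust $\mathbb R$. Pass to a limit. By the choice of $r_i$ and (F1), on compact subsets of $\mathbb R^3\times(-\infty,0)$ these flows satisfy

$$\iint|A|\longrightarrow0,\qquad\iint\Big|\mathbf H+\frac{x^\perp}{2|t|}\Big|^2\longrightarrow0.\tag{6.3}$$

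Together these imply $\iint|\mathbf H|^2\to0$. By Lemma 2.10(a), the limit equals a fixed stationary integral varifold $V$ for $t<0$.

At almost every point $p$, the varifold $V$ has a tangent plane with integer multiplicity. By a diagonal argument at $(p,0)$, Lemma 6.1 applies to this plane, so the multiplicity is one. By (F3), the convergence is smooth near $\{p\}\times(-\infty,0)$. By (6.3), $V$ coincides near $p$ with a plane $\Pi_p$ through the origin. Call such points $p$ *flat*.

**Claim 6.4.** *The plane $\Pi_p$ is the same for all flat points $p$.*

*Proof.* Suppose that $\Pi_p\ne\Pi_{p'}$. After moving $p$ and $p'$ slightly, we may assume that neither lies on $\Pi_p\cap\Pi_{p'}$. The plane $W$ spanned by $p$ and $p'$ then meets $\Pi_p$ and $\Pi_{p'}$ transversally, in the lines $\mathbb Rp$ and $\mathbb Rp'$.

Fix $R>|p|+|p'|$. After passing to a subsequence, there is a time $t<0$, regular for all $\mathcal N^i$, such that $\int_{\mathcal N^i_t\cap B(0,R)}|A|\to0$. By the coarea formula and Sard's theorem, there are parallel planes $W_i\to W$, transverse to $\mathcal N_t^i$, such that the curves $\Gamma_i=\mathcal N^i_t\cap W_i\cap B(0,R)$ satisfy $\int_{\Gamma_i}|A|\,d\mathcal H^1\to0$.

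So the oscillation of the normal of $\mathcal N_t^i$ along each component of $\Gamma_i$ tends to $0$. These components have no endpoints inside the ball. Hence the component passing near $p$ converges in $C^1$ to the whole diameter $\mathbb Rp\cap B(0,R)$, and likewise for $p'$. For large $i$ these two arcs cross transversally in $W_i$. This is impossible, because $\Gamma_i$ is embedded. ∎

Thus $V\le\mathcal H^2\llcorner\Pi$ for a single plane $\Pi\ni0$. Since $\Theta_O\ge1$, equality holds. Lemma 2.10(b) now gives $r_{\rm loc}(X_i)/r_i\to\infty$, a contradiction. ∎

*Proof of Theorem 1.1.* Let $(\mu^\infty_t)_{t\in I_\infty}$ be the limit of $\mathcal M^i$ and let $\mathcal M^\infty$ be its support. By (F2) and (F3), the limit is unit-regular and $\mathcal M^\infty$ is a weak set flow.

By (2.9), the measure $d\mu^i_t\,dt$ gives $P(X,r)$ mass at most $Cr^4$. So the maximal operator above is bounded on $L^\infty$. By Vitali's covering lemma it is of weak type $(1,1)$. Hence it is bounded on $L^2$, uniformly in $i$. Lemma 6.2, followed by (F4) and (F1), gives for large $i$
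$$\iint_Kr_{\rm loc}^{-2}\,d\mu_t^i\,dt\le C\iint_{K'}\big(1+|A|^2\big)\,d\mu^i_t\,dt\le C',$$
with $C'$ independent of $i$.

By Lemma 2.5(a), after passing to a subsequence, the functions $\min\{r_{\rm loc}^{\mathcal M^i},1\}$ converge locally uniformly to a function $r_\infty$, which is $1$-Lipschitz for the parabolic distance. We pass to the limit in the integrals of $(\min\{r_{\rm loc}^{\mathcal M^i},1\}+\varepsilon)^{-2}$ and let $\varepsilon\to0$. This shows that

$$\iint_Kr_\infty^{-2}\,d\mu_t^\infty\,dt<\infty\qquad\text{for all compact }K\subset\mathbb R^3\times I_\infty.\tag{6.5}$$

By Lemma 2.5(b), $r_{\rm loc}^{\mathcal M^\infty}\ge r_\infty$, and on $\{r_\infty>0\}$ the convergence is smooth with multiplicity one.

We claim that $r_\infty>0$ on $\mathcal M_t^\infty$ for almost all $t$. Fix $R$ and set
$$g_n(t)=\int_{B(0,R)\cap\{r_\infty<1/n\}}r_\infty^{-2}\,d\mu_t^\infty.$$
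By (6.5), almost every $t$ is a Lebesgue point of every $g_n$ and satisfies $g_n(t)\to0$. Suppose that for such a $t$ we had $r_\infty(x,t)=0$ at a point $x\in\mathcal M^\infty_t\cap B(0,R)$. Then the Lipschitz bound and (2.9) would give $g_n(t-\tau)\ge R_0^{-2}$ for each $n$ and all sufficiently small $\tau>0$. Hence $g_n(t)\ge R_0^{-2}$ for all $n$, a contradiction. As $R$ is arbitrary, the claim follows.

So almost every time $t$ is regular for $\mathcal M^\infty$, with $\mu_t^\infty=\mathcal H^2\llcorner\mathcal M^\infty_t$ and with $\mathcal M^i_t\to\mathcal M^\infty_t$ locally smoothly. At such times every compact subdomain of $\mathcal M_t^\infty$ embeds into $\mathcal M^i_t$ for large $i$, so the genus bound passes to the limit. Together with (6.5), this verifies all four conditions of Definition 2.6. ∎
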